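\documentclass[11pt]{amsart}

\usepackage{amssymb,amsthm,amsmath,enumerate}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\step}[1]{\medskip\noindent\textbf{\underline{STEP #1:}}}

\begin{document}

\title{The Exponent Pair Conjecture in $\F_q[T]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent We prove the function field analogue of the exponent pair conjecture in large characteristic. Given $\epsilon>0$ and a rational $\sigma>0$, we show that $(\epsilon,\frac12+\epsilon)$ is an exponent pair for phases whose derivative resembles $x^{-\sigma}$, over every finite field whose characteristic is large in terms of $\epsilon$ and $\sigma$. The field is fixed while the length of the sum grows, and it may be a prime field. Counterexamples show that the characteristic has to depend on both $\epsilon$ and $\sigma$. By the same method we obtain the Lindel\"of bound, again in large characteristic, for Epstein zeta-functions of binary quadratic forms with power series coefficients.
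\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\noindent Many questions in analytic number theory come down to cancellation in a sum $\sum_{n\in I}e^{2\pi iF(n)}$, where $I\subseteq[N,2N]$ is an interval and $F$ is smooth. In most applications $F'(x)$ is close, together with several of its derivatives, to $\frac XN(\frac xN)^{-\sigma}$ for some $\sigma>0$ and $X\geq N$. Following van der Corput and Phillips \cite{Phillips}, one calls $(\kappa,\lambda)$ an \emph{exponent pair} if
\begin{align*}
\sum_{n\in I}e^{2\pi iF(n)}\ll\Big(\frac XN\Big)^{\kappa}N^{\lambda}
\end{align*}
for all such $F$ (see \cite[Chapter 3]{GK} for the precise definition). The \emph{exponent pair conjecture} \cite[Chapter 3]{Montgomery} asserts that
\begin{align}\label{classical conjecture}
\sum_{n\in I}e^{2\pi iF(n)}\ll_{\epsilon,\sigma}\Big(\frac XN\Big)^{\epsilon}N^{\frac12+\epsilon}
\end{align}
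for every $\epsilon>0$. It implies the Lindel\"of hypothesis, and also the conjectured error terms in the circle and divisor problems. \\

\noindent Van der Corput's method gives the pair $(\frac16,\frac23)$. In 2017, Bourgain \cite{Bourgain} used decoupling to obtain
\begin{align*}
(\kappa,\lambda)=\Big(\frac{13}{84}+\epsilon,\ \frac{55}{84}+\epsilon\Big),
\end{align*}
and further pairs were later found by Tao, Trudgian and Yang \cite{TTY}. All of these are far from (\ref{classical conjecture}). \\

\noindent A related problem in two variables concerns the Epstein zeta-function $Z_G(s)$ of a positive definite binary quadratic form $G$ with real coefficients. Titchmarsh \cite{Titchmarsh} (see also Blomer \cite{Blomer}) showed that
\begin{align*}
Z_G\Big(\frac12+it\Big)\ll_{G,\epsilon}(1+\lvert t\rvert)^{\frac13+\epsilon}.
\end{align*}
The exponent is expected to be $\epsilon$. This is the counterpart for Eisenstein series of the sup-norm conjecture of Iwaniec and Sarnak \cite{IS}. \\

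\noindent Over $\F_q[T]$, Weil's Riemann hypothesis gives square-root cancellation for the multiplicative characters that correspond to $n^{it}$. It does not give (\ref{classical conjecture}) for a general phase, nor does it apply to a general Epstein zeta-function, because in neither case is there an Euler product. The methods of Weyl and Vinogradov have been adapted to this setting (see Kubota \cite{Kubota} and L\^e, Liu and Wooley \cite{LLW}), but their savings tend to zero as the degree of the phase grows. \\

\noindent Geometric methods have come close to square-root cancellation for certain other sums. Building on work of Hast and Matei \cite{HM}, Sawin \cite{SawinShort} proved that
\begin{align*}
\bigg\lvert\sum_{\deg g<h}d_k(f+g)-\binom{n+k-1}{k-1}q^h\bigg\rvert
\leq3\binom{n+k-1}{k-1}(k+2)^{2n-h}q^{\frac12\left(h+\lfloor\frac np\rfloor-\lfloor\frac{n-h}p\rfloor+1\right)}
\end{align*}
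for $f$ monic of degree $n>h$, where $p$ is the characteristic and $d_k$ is the $k$-th divisor function. In \cite{SawinWaring} he estimated the Weyl sums of Waring's problem by means of Katz's theorem on singular exponential sums \cite{Katz}. Sawin and Shusterman \cite{SS} treated short sums of trace functions. \\

\noindent In this paper we prove the analogue of (\ref{classical conjecture}) over $\F_q[T]$ when the characteristic is large in terms of $\epsilon$ and $\sigma$, and we show that the statement is false without this proviso. As in the classical conjecture, we assume only that finitely many Taylor coefficients of the phase are close to those of the model. We also prove the corresponding bound for Epstein zeta-functions. To our knowledge, neither estimate was known. Our arguments give no information about sums over the integers. \\

\noindent On a short interval the phase becomes a polynomial in the coefficients of the summation variable. Its part of highest degree comes from the last Taylor coefficient, and is in general too singular to be useful. We therefore give each coefficient a weight equal to its position. The part of highest weight involves all the Taylor coefficients at once, and it depends only on the model phase. We bound its critical locus by comparing the degree of a polynomial with its order of vanishing, adapting the logarithmic derivative argument of \cite[Section 2]{SawinShort}. The general plan, which is to combine a small singular locus with a constant that grows only exponentially, is that of \cite{SawinShort,SawinWaring}.

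\section{Statement of Results}

\noindent Let $\F_q$ be a finite field of characteristic $p$, and let $\M_n$ be the set of monic polynomials of degree $n\geq1$ in $\F_q[T]$. We always write $N:=q^n$. We put
\begin{align*}
u:=T^{-1},\qquad\Ocal:=\F_q[[u]],\qquad K_\infty:=\F_q((u)),
\end{align*}
and give $K_\infty$ the absolute value with $\lvert T\rvert=q$. For $\xi\in K_\infty$ we write $[u^i]\xi$ for the coefficient of $u^i$, and $\lVert\xi\rVert$ for the distance from $\xi$ to $\F_q[T]$. We fix a non-trivial additive character $\psi$ of $\F_q$ and define $e(\xi):=\psi([u^1]\xi)$. Thus $e(\xi)=1$ whenever $\lVert\xi\rVert\leq q^{-2}$.

\begin{definition}[Interval]
Let $1\leq t\leq n+1$. An \emph{interval of depth $t$} in $\M_n$ is a set of the form
\begin{align*}
\{f\in\M_n:\lvert f-f_0\rvert\leq Nq^{-t}\},\qquad f_0\in\M_n.
\end{align*}
It has $q^{n-t+1}$ elements. In particular, $\M_n$ is an interval of depth $1$.
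\end{definition}

\begin{definition}[Model Polynomial]
For $\sigma\in\F_p$ and $1\leq J<p$ we define
\begin{align*}
\phi_{\sigma,J}(Y):=\sum_{j=1}^Jb_jY^j\in\F_p[Y],\qquad b_j:=\frac1j\binom{-\sigma}{j-1}.
\end{align*}
This is the Taylor polynomial of a primitive of $(1+Y)^{-\sigma}$. A rational number $\sigma$ whose denominator is prime to $p$ is regarded as an element of $\F_p$.
\end{definition}

\begin{definition}[Phase]\label{phase}
Let $I\subseteq\M_n$ be an interval. A function $F:I\to K_\infty$ is a \emph{phase of type $(\sigma,J)$ and size $X$} if there exist $\alpha\in K_\infty$ with $\lvert\alpha\rvert=X$, and functions $F_1,\ldots,F_J:I\to K_\infty$, such that for all $x,x+y\in I$ we have
\begin{align}
\Big\lvert F(x+y)-F(x)-\sum_{j=1}^JF_j(x)y^j\Big\rvert&\leq X\Big(\frac{\lvert y\rvert}N\Big)^{J+1},\label{Taylor}\\
\big\lvert F_j(x)-b_j\alpha T^{-nj}\big\rvert&<XN^{-j}\qquad(1\leq j\leq J).\label{closeness}
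\end{align}
\end{definition}

\noindent These are the classical conditions, with Taylor coefficients in place of derivatives. The basic examples are the monomials
\begin{align}\label{monomial}
F(x)=\beta\Big(\frac x{T^n}\Big)^c,\qquad\beta\in K_\infty^*,\quad c\in\Z_p^*,
\end{align}
where the power is defined by the binomial series. Taking $\alpha=c\beta$ and $F_j(x)=\beta\binom cj(x/T^n)^{c-j}T^{-nj}$, we see that (\ref{monomial}) has type $(1-c,J)$ and size $\lvert\beta\rvert$ for every $J<p$. For instance, $A/x$ has type $(2,J)$. One may also add any function whose Taylor coefficients and remainder are of smaller order, such as $\theta x$ with $\lvert\theta\rvert<X/N$. \\

\noindent Our first main result is the exponent pair conjecture.

\begin{theorem}\label{main}
Let $\epsilon>0$, and let $\sigma>0$ be rational. There exist integers $J=J(\epsilon)$ and $p_0=p_0(\epsilon,\sigma)$ with the following property. If $p\geq p_0$, if $I\subseteq\M_n$ is an interval, and if $F$ is a phase on $I$ of type $(\sigma,J)$ and size $X\geq N$, then
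\begin{align*}
\Big\lvert\sum_{f\in I}e\big(F(f)\big)\Big\rvert\leq q^2\Big(\frac XN\Big)^\epsilon N^{\frac12+\epsilon}.
\end{align*}
\end{theorem}

\noindent The exponent $\frac12$ cannot be lowered, since the mean square of $\sum_{f\in\M_n}e(F(f)+\theta f)$ over $\lvert\theta\rvert<1$ is $N$. We deduce Theorem \ref{main} from an explicit estimate that holds over every finite field. For $\sigma\in\F_p$, define
\begin{align*}
h(\sigma):=\min\{a+b:a,b\in\Z,\ a\geq0,\ b\geq1,\ a+\sigma b=0\text{ in }\F_p\}.
\end{align*}
Taking $b=1$ shows that $h(\sigma)\leq p$. Also, $h(1)=p$.

\begin{theorem}\label{explicit}
Let $\sigma\in\F_p$ and $1\leq J<p$. If $F$ is a phase of type $(\sigma,J)$ and size $X\geq N$ on an interval $I\subseteq\M_n$, then
\begin{align*}
\Big\lvert\sum_{f\in I}e\big(F(f)\big)\Big\rvert\leq q\,(4J+5)^n\,N^{\frac12}\,(qX)^{\frac1{J+1}+\frac1{h(\sigma)}}.
\end{align*}
\end{theorem}

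\noindent For $H<p$ there are at most $H^2$ residues $\sigma$ with $h(\sigma)\leq H$. So, Theorem \ref{explicit} also gives nearly square-root cancellation for most $p$-adic exponents $c$ in (\ref{monomial}) when $p$ is large.

\begin{corollary}\label{discrepancy}
Under the hypotheses of Theorem \ref{main}, for all $\theta\in K_\infty$ and all integers $r\geq0$ we have
\begin{align*}
\Big\lvert\#\big\{f\in I:\lVert F(f)-\theta\rVert<q^{-r}\big\}-q^{-r}\#I\Big\rvert\leq q^2\Big(\frac{q^rX}N\Big)^\epsilon N^{\frac12+\epsilon}.
\end{align*}
\end{corollary}

\noindent The next result explains why the characteristic must be large.

\begin{theorem}\label{sharpness}
Let $c\in\Z_p$ satisfy $c\equiv k\pmod p$, where $1\leq k\leq p-1$. Let $F(x)=T^{kn}(x/T^n)^c$, which is a monomial of size $X=N^k$. Then, for every $n\geq1$, there is an interval $I\subseteq\M_n$ such that
\begin{align*}
\sum_{f\in I}e\big(F(f)\big)=\#I\geq q^{-1}N^{1-\frac kp}.
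\end{align*}
\end{theorem}

\begin{remark}
First take $p$ odd and $\sigma=1-c=p$, so that $k=1$. We see that the estimate of Theorem \ref{main} fails for every $\epsilon<\frac16$. Hence, $p_0$ must depend on $\sigma$. Next take $\sigma=\frac13$ and $p\equiv1\pmod3$, so that $k=\frac{p+2}3$. The estimate would require $k\epsilon\geq\frac12-\frac kp$, and so it fails for every $\epsilon<\frac1{6p}$. Hence, $p_0$ must depend on $\epsilon$. Both failures persist if $q^2$ is replaced by any constant independent of $n$.
\end{remark}

\noindent We now turn to two variables.

\begin{definition}[Epstein Zeta-function]\label{Epstein definition}
Let $G$ be a binary quadratic form with coefficients in $\Ocal$, whose reduction $\overline G$ modulo $u$ has no non-trivial zero in $\F_q^2$. Let $\chi$ be a unitary character of $K_\infty^*$ of \emph{level} $m\geq1$, meaning that $\chi$ is trivial on $1+u^{m+1}\Ocal$ but not on $1+u^m\Ocal$. For $\operatorname{Re}(s)>1$ we define
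\begin{align*}
Z_G(s,\chi):=\sum_{\substack{f,g\in\F_q[T]\\(f,g)\neq(0,0)}}\frac{\chi\big(G(f,g)\big)}{\lvert G(f,g)\rvert^s}.
\end{align*}
\end{definition}

\noindent Here $\chi$ corresponds to the character $x\mapsto x^{-it}$ of the positive reals, and $q^m$ corresponds to $\lvert t\rvert$. The coefficients of $G$ may be transcendental. Our second main result is uniform in $G$.

\begin{theorem}\label{Epstein}
The function $Z_G(s,\chi)$ is a polynomial in $q^{-2s}$. For every $\epsilon>0$ there exists $p_1=p_1(\epsilon)$ such that, if $p\geq p_1$, then
\begin{align*}
\lvert Z_G(s,\chi)\rvert\leq q^{3+\epsilon m}
\end{align*}
for all $G$ and $\chi$ as in Definition \ref{Epstein definition} and all $s$ with $\operatorname{Re}(s)=\frac12$.
\end{theorem}

\noindent We do not know whether the restriction on $p$ is needed in Theorem \ref{Epstein}.

\section{Function Field Background}

\noindent We collect here the two deep theorems that we quote, followed by two elementary lemmas. Dimensions are always taken over an algebraic closure, and the empty set has dimension $-1$. \\

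\noindent The first theorem is due to Hooley and Katz \cite{Hooley}. A version with explicit constants is given in \cite[Theorem 6.1]{GL}.

\begin{theorem}[Points on Singular Hypersurfaces]\label{HK}
Let $k\geq1$, and let $H$ be a non-zero form of degree $m$ in $k+1$ variables over a finite field $\F_Q$. Suppose that the common zeros in $\mathbb P^k$ of $H$ and its partial derivatives form a set of dimension at most $d$, where $d\geq-1$. Then,
\begin{align*}
\#\{z\in\mathbb P^k(\F_Q):H(z)=0\}=\frac{Q^k-1}{Q-1}+O_{k,m}\Big(Q^{\frac{k+d}2}\Big).
\end{align*}
\end{theorem}

\noindent There is no condition on the characteristic. The statement is trivial when $d\geq k-2$, and otherwise $H$ is absolutely irreducible. The second theorem is the rationality theorem of Dwork and Grothendieck, together with Bombieri's bound for the degree \cite{Bombieri}.

\begin{theorem}[Total Degree of an $L$-function]\label{Bombieri}
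Let $W\in\F_q[x_1,\ldots,x_\ell]$ have degree at most $J$, and define
\begin{align}\label{S_r}
S_r(W):=\sum_{x\in\F_{q^r}^\ell}\psi\big(\operatorname{Tr}_{\F_{q^r}/\F_q}W(x)\big).
\end{align}
Then, $\exp\big(\sum_{r\geq1}S_r(W)z^r/r\big)$ is a rational function of $z$. Its total number of zeros and poles in $\mathbb C$, counted with multiplicity, is at most $(4J+5)^\ell$.
\end{theorem}

\begin{definition}[Weights]
Suppose that the variables $x_1,\ldots,x_\ell$ are assigned positive integers $w_1,\ldots,w_\ell$. The \emph{weight} of the monomial $\prod_ix_i^{a_i}$ is $\sum_ia_iw_i$. A polynomial is \emph{isobaric of weight $m$} if all of its monomials have weight $m$. We allow the zero polynomial.
\end{definition}

\begin{lemma}\label{cone}
Let $V\subseteq\mathbb A^\ell$ be the zero set of some isobaric polynomials of positive weight, and let $V'\subseteq V$ be cut out by $k$ further such polynomials. Then, $\dim V\leq\dim V'+k$.
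\end{lemma}

\begin{proof}
The connected group $\mathbb G_m$ acts on $V$ by $x_i\mapsto\lambda^{w_i}x_i$, and so it preserves each irreducible component. The components are closed, and therefore they all contain the origin. The $k$ further polynomials vanish at the origin, so the result follows from Krull's principal ideal theorem.
\end{proof}

\noindent Finally, we need the formula of Postnikov \cite{Postnikov} in our setting. Note that $\phi_{1,J}(Z)=\sum_{j=1}^J(-1)^{j-1}Z^j/j$ is the truncated logarithm. For $J<p$ we have
\begin{align}\label{log additivity}
\phi_{1,J}(Z_1+Z_2+Z_1Z_2)\equiv\phi_{1,J}(Z_1)+\phi_{1,J}(Z_2)\pmod{(Z_1,Z_2)^{J+1}},
\end{align}
because this congruence holds over $\mathbb Q$ and its denominators are prime to $p$.

\begin{lemma}\label{Postnikov}
Let $\chi$ have level $m$. Suppose that $1\leq J<p$, $1\leq t\leq m$ and $t(J+1)>m$. Then, there exists $A\in\Ocal$ with $A(0)\neq0$ such that
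\begin{align*}
\chi(1+Z)=\psi\big([u^m]A\,\phi_{1,J}(Z)\big)\qquad\text{for all }Z\in u^t\Ocal.
\end{align*}
\end{lemma}

\begin{proof}
By (\ref{log additivity}), the map $1+Z\mapsto\phi_{1,J}(Z)$ induces a homomorphism
\begin{align*}
(1+u^t\Ocal)/(1+u^{m+1}\Ocal)\longrightarrow u^t\Ocal/u^{m+1}\Ocal.
\end{align*}
It is injective because $\lvert\phi_{1,J}(Z)\rvert=\lvert Z\rvert$, and hence it is bijective. Every character of the group on the right has the form $Z\mapsto\psi([u^m]AZ)$ with $A\in\Ocal$. This gives the formula. In particular, $\chi(1+cu^m)=\psi(A(0)c)$ for $c\in\F_q$, and so $A(0)\neq0$.
\end{proof}

\section{Exponential Sums with Weighted Variables}

\noindent In this section we bound a complete exponential sum in terms of the critical locus of its part of highest weight. When all weights equal $1$, such a bound is due to Katz \cite{Katz}. For our applications it is essential that the constant depends on the ordinary degree only, and not on the weights.

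\begin{proposition}\label{weighted}
Let $x_1,\ldots,x_\ell$ have weights $1\leq w_1,\ldots,w_\ell<m$, and let $\nu$ be the number of $i$ with $p\mid w_i$. Let $W\in\F_q[x_1,\ldots,x_\ell]$ have ordinary degree at most $J$, and suppose that all of its monomials have weight at most $m$. Let $W_m$ be its part of weight $m$, and put
\begin{align*}
\delta:=\dim\Big\{x\in\mathbb A^\ell:\frac{\partial W_m}{\partial x_i}(x)=0\text{ for all }i\Big\}.
\end{align*}
Then,
\begin{align*}
\Big\lvert\sum_{x\in\F_q^\ell}\psi\big(W(x)\big)\Big\rvert\leq(4J+5)^\ell\,q^{\frac{\ell+\delta+\nu}2+1}.
\end{align*}
\end{proposition}

\noindent We begin with an estimate for ordinary degrees in which the constant is not specified.

\begin{lemma}\label{unweighted}
Let $g\in\F_Q[z_1,\ldots,z_k]$ have degree $m$, where $k,m\geq2$, and let $g_m$ be its homogeneous part of degree $m$. Suppose that the common zeros in $\mathbb A^k$ of the partial derivatives of $g_m$ form a set of dimension at most $d$. Then, for every non-trivial additive character $\Psi$ of $\F_Q$,
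\begin{align*}
\sum_{z\in\F_Q^k}\Psi\big(g(z)\big)\ll_{k,m}Q^{\frac{k+d}2+1}.
\end{align*}
\end{lemma}

\begin{proof}
The origin is a common zero, so $d\geq0$. The hypersurface $g_m=0$ in $\mathbb P^{k-1}$ has singular locus of dimension at most $d-1$. For $c\in\F_Q$, consider the hypersurface in $\mathbb P^k$ defined by the homogenisation of $g-c$. Its singular locus meets the hyperplane at infinity in a set of dimension at most $d-1$, and so it has dimension at most $d$. We apply Theorem \ref{HK} to both hypersurfaces and subtract. This gives
\begin{align*}
\#\{z\in\F_Q^k:g(z)=c\}=Q^{k-1}+O_{k,m}\Big(Q^{\frac{k+d}2}\Big).
\end{align*}
We multiply by $\Psi(c)$ and sum over $c$. The main terms cancel.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weighted}]
If $W_m=0$, then $\delta=\ell$ and the bound is trivial. So, suppose that $W_m\neq0$. Define the surjective map
\begin{align*}
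\Pi:\mathbb A^{2\ell}\longrightarrow\mathbb A^\ell,\qquad\Pi(y,z):=\big(y_1^{w_1}+z_1^{w_1},\ldots,y_\ell^{w_\ell}+z_\ell^{w_\ell}\big).
\end{align*}
For every constant vector $v$, the polynomial $W(\Pi(y,z)+v)$ has degree $m$. Its homogeneous part of degree $m$ is $W_m\circ\Pi$, which does not depend on $v$.

\step{1} We show that the critical locus of $W_m\circ\Pi$ has dimension at most $\ell+\delta+\nu$. Let $E:=\{i:p\mid w_i\}$. We partition the critical points $(y,z)$ according to the set
\begin{align*}
B:=\{i\notin E:y_i=z_i=0\}.
\end{align*}
Put $x=\Pi(y,z)$. By the chain rule,
\begin{align*}
w_iy_i^{w_i-1}\frac{\partial W_m}{\partial x_i}(x)=w_iz_i^{w_i-1}\frac{\partial W_m}{\partial x_i}(x)=0
\end{align*}
for all $i$. Hence, $x$ lies in
\begin{align*}
V_B:=\Big\{x:\frac{\partial W_m}{\partial x_i}(x)=0\text{ for all }i\notin B\cup E\Big\}.
\end{align*}
Each $\partial W_m/\partial x_i$ is isobaric of weight $m-w_i>0$. So, Lemma \ref{cone} gives $\dim V_B\leq\delta+\nu+\#B$. Once $x$ is fixed, the pair $(y_i,z_i)$ lies on a curve if $i\notin B$, and is zero if $i\in B$. Therefore, the critical points belonging to $B$ form a set of dimension at most
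\begin{align*}
(\delta+\nu+\#B)+(\ell-\#B)=\ell+\delta+\nu.
\end{align*}

\step{2} Let $Q=q^r$ and $\Psi=\psi\circ\operatorname{Tr}_{\F_Q/\F_q}$. For fixed $(y,z)$, the vector $\Pi(y,z)+v$ runs over $\F_Q^\ell$ as $v$ does. So, in the notation of (\ref{S_r}),
\begin{align*}
S_r(W)=Q^{-2\ell}\sum_{v\in\F_Q^\ell}\ \sum_{(y,z)\in\F_Q^{2\ell}}\Psi\Big(W\big(\Pi(y,z)+v\big)\Big).
\end{align*}
We apply Lemma \ref{unweighted} to the inner sum, with $k=2\ell$ and $d=\ell+\delta+\nu$. We obtain
\begin{align}\label{all extensions}
S_r(W)\ll_{\ell,m}Q^{-\ell}Q^{\frac{3\ell+\delta+\nu}2+1}=\rho^r,\qquad\text{where }\rho:=q^{\frac{\ell+\delta+\nu}2+1}.
\end{align}
The implied constant does not depend on $r$.

\step{3} We replace this constant by the standard rationality argument. By Theorem \ref{Bombieri}, there are distinct non-zero complex numbers $\gamma_j$ and non-zero integers $c_j$ such that
\begin{align*}
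S_r(W)=\sum_jc_j\gamma_j^r\quad\text{for all }r\geq1,\qquad\sum_j\lvert c_j\rvert\leq(4J+5)^\ell.
\end{align*}
The rational function $\sum_{r\geq1}S_r(W)z^r$ has a pole at each $\gamma_j^{-1}$, while by (\ref{all extensions}) the series converges for $\lvert z\rvert<\rho^{-1}$. Hence, $\lvert\gamma_j\rvert\leq\rho$ for all $j$. Taking $r=1$ completes the proof.
\end{proof}

\section{The Critical Locus of the Model Phase}

\noindent We now estimate the dimension $\delta$ for the polynomials that arise from the model. This is the only place where the value of $\sigma$ matters.

\begin{proposition}\label{critical}
Let $\sigma\in\F_p$ and $1\leq J<p$. Suppose that $1\leq t\leq n<m$ and $t(J+1)>m$. Put
\begin{align}\label{U}
Y:=\sum_{i=t}^nx_iu^i,\qquad U_\sigma(x_t,\ldots,x_n):=[u^m]\phi_{\sigma,J}(Y).
\end{align}
Then, the set $V$ of common zeros of the partial derivatives of $U_\sigma$ satisfies
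\begin{align*}
\dim V\leq t-1+\frac m{h(\sigma)}.
\end{align*}
\end{proposition}

\begin{proof}
Give $x_i$ weight $i$. Let $\tau\in\{0,\ldots,p-1\}$ represent $-\sigma$, and put $D:=1+Y$.

\step{1} By the definition of $\phi_{\sigma,J}$, we have
\begin{align*}
\phi_{\sigma,J}'(Y)=\sum_{j=0}^{J-1}\binom\tau jY^j\equiv D^\tau\pmod{u^{tJ}}.
\end{align*}
For $t\leq i\leq n$ we have $m-i\leq m-t<tJ$, and so
\begin{align*}
\frac{\partial U_\sigma}{\partial x_i}=[u^{m-i}]\phi_{\sigma,J}'(Y)=[u^{m-i}]D^\tau.
\end{align*}
Let $V'\subseteq V$ be defined by the equations
\begin{align}\label{window}
[u^{m-i}]D^\tau=0\qquad(1\leq i\leq n).
\end{align}
These are isobaric of weight $m-i>0$, and only $t-1$ of them are not among the equations of $V$. By Lemma \ref{cone}, it suffices to prove that $\dim V'\leq m/h(\sigma)$.

\step{2} Fix a point of $V'$, so that $D\in\overline{\F}_q[u]$ satisfies $D(0)=1$ and $\deg D\leq n$. By (\ref{window}), there is a polynomial $P$ with
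\begin{align*}
D^\tau\equiv P\pmod{u^m},\qquad\deg P\leq m-n-1,\qquad P(0)=1.
\end{align*}
From here on, a prime denotes differentiation with respect to $u$. Since $D\cdot(D^\tau)'=\tau D'D^\tau$, we obtain
\begin{align*}
DP'-\tau D'P\equiv0\pmod{u^{m-1}}.
\end{align*}
The left side has degree at most $m-2$, and so it is zero. That is,
\begin{align}\label{log derivative}
\frac{P'}P+\sigma\frac{D'}D=0.
\end{align}

\step{3} Consider a root of $D$ of multiplicity $b\geq1$, and let $a\geq0$ be its multiplicity as a root of $P$. Taking residues in (\ref{log derivative}) gives $a+\sigma b=0$ in $\F_p$. Hence, $a+b\geq h(\sigma)$. If $D$ has $r$ distinct roots, then summing over them gives
\begin{align*}
r\,h(\sigma)\leq\deg P+\deg D<m.
\end{align*}
Thus, $D=\prod_{j=1}^r(1-z_ju)^{e_j}$ with $r\leq m/h(\sigma)$. There are finitely many choices for $r,e_1,\ldots,e_r$, and each gives a family of dimension at most $r$. Since $D$ determines the point of $V'$, we conclude that $\dim V'\leq m/h(\sigma)$.
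\end{proof}

\section{The Exponent Pair Conjecture}

\noindent We prove the explicit estimate first, and then deduce Theorem \ref{main} and Corollary \ref{discrepancy}. The counterexamples come last.

\begin{proof}[Proof of Theorem \ref{explicit}]
Write $X=q^{m-1}$. The hypothesis $X\geq N$ says that $m>n$. Let $\alpha$ be as in Definition \ref{phase}, and let $\alpha_0\neq0$ be its coefficient of $T^{m-1}$. Put
\begin{align*}
t_0:=\Big\lfloor\frac m{J+1}\Big\rfloor+1,
\end{align*}
so that $t(J+1)>m$ for all $t\geq t_0$.

\step{1} Suppose that $I$ has depth $t$, where $t_0\leq t\leq n$. Fix $f_0\in I$. The elements of $I$ are the polynomials
\begin{align*}
f=f_0+T^nY,\qquad Y=\sum_{i=t}^nx_iu^i,\qquad x_t,\ldots,x_n\in\F_q.
\end{align*}
By (\ref{closeness}), we can write $F_j(f_0)T^{nj}=T^{m-1}A_j$, where $A_j\in\Ocal$ and $A_j(0)=\alpha_0b_j$. The remainder in (\ref{Taylor}) has absolute value at most $q^{m-1-t(J+1)}\leq q^{-2}$. Hence,
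\begin{align*}
e\big(F(f)\big)=e\big(F(f_0)\big)\,\psi\big(W(x_t,\ldots,x_n)\big),\qquad W:=[u^m]\sum_{j=1}^JA_jY^j.
\end{align*}
The polynomial $W$ has ordinary degree at most $J$. Give $x_i$ weight $i$. The term in $u^k$ of $A_j$ contributes a multiple of $[u^{m-k}]Y^j$, which is isobaric of weight $m-k$. Therefore, all monomials of $W$ have weight at most $m$, and
\begin{align*}
W_m=\alpha_0[u^m]\phi_{\sigma,J}(Y)=\alpha_0U_\sigma.
\end{align*}

\step{2} We apply Proposition \ref{weighted}. Here $\ell=n-t+1$. By Proposition \ref{critical} and the bound $h(\sigma)\leq p$, we have
\begin{align*}
\ell+\delta\leq n+\frac m{h(\sigma)},\qquad\nu\leq\frac np\leq\frac m{h(\sigma)}.
\end{align*}
Hence,
\begin{align}\label{local bound}
\Big\lvert\sum_{f\in I}e\big(F(f)\big)\Big\rvert\leq(4J+5)^n\,q^{\frac n2+\frac m{h(\sigma)}+1}.
\end{align}
This also holds for an interval of depth $n+1$, which is a single point.

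\step{3} Now let $I$ be arbitrary. It is a disjoint union of at most $q^{t_0-1}\leq q^{m/(J+1)}$ intervals of depth at least $\min(t_0,n+1)$. The restriction of $F$ to each of these is a phase of the same type and size. We apply (\ref{local bound}) to each one, and recall that $q^m=qX$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\epsilon\leq1$. Write $\sigma=\sigma_1/\sigma_2$, where $\sigma_1,\sigma_2$ are positive integers, and suppose that $p\nmid\sigma_2$. If $a\geq0$, $b\geq1$ and $a+\sigma b=0$ in $\F_p$, then $\sigma_2a+\sigma_1b$ is a positive multiple of $p$. Hence,
\begin{align*}
h(\sigma)\geq\frac p{\max(\sigma_1,\sigma_2)}.
\end{align*}
Let $J:=\lceil4/\epsilon\rceil$, and choose $p_0>J$ such that
\begin{align*}
p_0\geq\frac4\epsilon\max(\sigma_1,\sigma_2)\qquad\text{and}\qquad p_0^{\epsilon/2}\geq4J+5.
\end{align*}
For $p\geq p_0$ we have $p\nmid\sigma_2$ and $(4J+5)^n\leq N^{\epsilon/2}$. So, Theorem \ref{explicit} gives
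\begin{align*}
\Big\lvert\sum_{f\in I}e\big(F(f)\big)\Big\rvert\leq qN^{\frac12+\frac\epsilon2}(qX)^{\frac\epsilon2}\leq q^2\Big(\frac XN\Big)^\epsilon N^{\frac12+\epsilon}.
\end{align*}
\end{proof}

\begin{proof}[Proof of Corollary \ref{discrepancy}]
By orthogonality, the indicator function of the condition $\lVert\xi\rVert<q^{-r}$ is $q^{-r}\sum_{\lvert g\rvert<q^r}e(g\xi)$, where $g$ runs over $\F_q[T]$. We take $\xi=F(f)-\theta$ and sum over $f\in I$. The term $g=0$ gives $q^{-r}\#I$. For $g\neq0$, the function $gF$ is a phase of type $(\sigma,J)$ and size $\lvert g\rvert X$, and so Theorem \ref{main} applies to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharpness}]
Let $t:=\lfloor(kn+1)/p\rfloor+1$, so that $t\leq n+1$ and $pt\geq kn+2$. Let $I$ be the interval of depth $t$ containing $T^n$. For $f\in I$ we have $f/T^n\in1+u^t\Ocal$. Since $c-k\in p\Z_p$, it follows that $(f/T^n)^{c-k}\in1+u^{pt}\Ocal$. Hence,
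\begin{align*}
\lvert F(f)-f^k\rvert=\lvert f\rvert^k\,\big\lvert(f/T^n)^{c-k}-1\big\rvert\leq q^{kn-pt}\leq q^{-2}.
\end{align*}
So, $e(F(f))=1$ for all $f\in I$. Finally, $\#I=q^{n-t+1}\geq q^{n-(kn+1)/p}\geq q^{-1}N^{1-k/p}$.
\end{proof}

\section{The Lindel\"of Bound for Epstein Zeta-functions}

\noindent The form $G$ need not factor over any extension of the constant field. However, its reduction does, and only the reduction affects the part of highest weight.

\begin{proof}[Proof of Theorem \ref{Epstein}]
Since $\overline G$ has no non-trivial zero, we have $\lvert G(f,g)\rvert=\max(\lvert f\rvert,\lvert g\rvert)^2$. Hence,
\begin{align}\label{Z expansion}
Z_G(s,\chi)=\sum_{n\geq0}C_nq^{-2ns},\qquad C_n:=\sum_{\max(\lvert f\rvert,\lvert g\rvert)=q^n}\chi\big(G(f,g)\big).
\end{align}
The form $\overline G$ is a product of two non-proportional linear forms over $\F_{q^2}$. So, for each non-zero $\overline v\in\F_q^2$, we can write
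\begin{align}\label{factorisation}
\frac{\overline G(\overline v+\mathbf Y)}{\overline G(\overline v)}=\big(1+L_1(\mathbf Y)\big)\big(1+L_2(\mathbf Y)\big),
\end{align}
where $\mathbf Y=(Y_1,Y_2)$ and $L_1,L_2$ are linearly independent linear forms over $\F_{q^2}$.

\step{1} We show that $C_n=0$ for $n\geq m$. Let $(f,g)$ be a pair in the sum $C_n$, and let $\overline v\neq0$ be its vector of coefficients of $T^n$. If we add $T^{n-m}\mathbf c$ to $(f,g)$, where $\mathbf c\in\F_q^2$, then we obtain another pair in the sum. The value of $G$ is multiplied by an element of
\begin{align*}
1+\big(L_1(\mathbf c)+L_2(\mathbf c)\big)u^m+u^{m+1}\Ocal.
\end{align*}
Now, $L_1+L_2$ is a non-zero linear form over $\F_q$, and $c\mapsto\chi(1+cu^m)$ is a non-trivial additive character of $\F_q$. Averaging over $\mathbf c$ gives $C_n=0$. In particular, $Z_G(s,\chi)$ is a polynomial in $q^{-2s}$.

\step{2} Now let $n<m$ and $1\leq J<p$, and put $t:=\lfloor m/(J+1)\rfloor+1$. Suppose first that $t\leq n$. We divide the pairs in $C_n$ into at most $q^{2t}$ boxes of the form
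\begin{align*}
(f,g)=T^n(v+\mathbf Y),\qquad Y_k=\sum_{i=t}^nx_{k,i}u^i\quad(k=1,2).
\end{align*}
Here $v\in\Ocal^2$ is fixed and has reduction $\overline v\neq0$, and the $x_{k,i}$ run over $\F_q$. We have $G(v+\mathbf Y)/G(v)=1+R(\mathbf Y)$, where $R\in\Ocal[Y_1,Y_2]$ has no constant term.

Let $\Phi\in\Ocal[Y_1,Y_2]$ consist of the terms of $\phi_{1,J}(R(\mathbf Y))$ of total degree at most $J$. On the box, the remaining terms are divisible by $u^{t(J+1)}$, and hence by $u^{m+1}$. So, Lemma \ref{Postnikov} gives
\begin{align*}
\chi\big(G(f,g)\big)=\chi\big(T^{2n}G(v)\big)\,\psi(W),\qquad W:=[u^m]A\,\Phi(\mathbf Y),
\end{align*}
where $A\in\Ocal$ and $A(0)\neq0$. The polynomial $W$ has degree at most $J$ in the $\ell=2(n-t+1)$ variables $x_{k,i}$.

\step{3} Give $x_{k,i}$ weight $i$. All monomials of $W$ have weight at most $m$. By (\ref{log additivity}) and (\ref{factorisation}), the reduction of $\Phi$ modulo $u$ is $\phi_{1,J}(L_1)+\phi_{1,J}(L_2)$. We make the invertible linear change of variables
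\begin{align*}
x_i':=L_1(x_{1,i},x_{2,i}),\qquad x_i'':=L_2(x_{1,i},x_{2,i})\qquad(t\leq i\leq n)
\end{align*}
over $\F_{q^2}$. In the notation of (\ref{U}), the part of $W$ of weight $m$ becomes
\begin{align*}
W_m=A(0)\big(U_1(x')+U_1(x'')\big).
\end{align*}
Its critical locus is therefore a product of two copies of the critical locus of $U_1$. Since $h(1)=p$, Proposition \ref{critical} gives $\delta\leq2(t-1)+2m/p$. Also, $\nu\leq2n/p\leq2m/p$. By Proposition \ref{weighted}, the sum over the box has absolute value at most
\begin{align*}
(4J+5)^{2m}q^{n+\frac{2m}p+1}.
\end{align*}
The number of boxes is at most $q^{2t}\leq q^{2+2m/(J+1)}$, and $p\geq J+1$. Hence,
\begin{align}\label{C_n bound}
q^{-n}\lvert C_n\rvert\leq(4J+5)^{2m}q^{3+\frac{4m}{J+1}}.
\end{align}
If instead $t>n$, then $\lvert C_n\rvert\leq q^{2n+2}\leq q^{2t}$, and (\ref{C_n bound}) holds trivially.

\step{4} Let $J:=\lceil8/\epsilon\rceil$, and choose $p_1>J$ such that $p_1^{\epsilon/2}\geq2(4J+5)^2$. Suppose that $p\geq p_1$ and $\operatorname{Re}(s)=\frac12$. By (\ref{Z expansion}), Step 1, (\ref{C_n bound}) and the inequality $m\leq2^m$, we have
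\begin{align*}
\lvert Z_G(s,\chi)\rvert\leq\sum_{n=0}^{m-1}q^{-n}\lvert C_n\rvert\leq\big(2(4J+5)^2\big)^mq^{3+\frac{\epsilon m}2}\leq q^{3+\epsilon m}.
\end{align*}
\end{proof}

\end{document}
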